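\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hV}{\hat V}
\newcommand{\rmd}{\mathrm d}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bifurcation analysis of random attractors at the onset of chaos}
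\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how a random strange attractor is born when the first Lyapunov exponent $\lambda_1$ of a dissipative SDE with additive noise becomes positive. The law of the attractor and its sample measure, divided by $\lambda_1$, converges to the infinite law of an incipient attractor of the critical flow. The logarithm of the diameter rescales to a reflected Brownian motion, and the topological entropy and the excess of the box dimension over one are both of order $\lambda_1$. In the plane no non-degeneracy assumption is needed, so the result applies to the onset of shear-induced chaos in the stochastic Hopf normal form. In higher dimensions only linear skew products are excluded.

\bigskip
\noindent\textit{Key words}. Lyapunov exponent, on-off intermittency, random attractor, shear-induced chaos, stochastic bifurcation

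\noindent\textit{Mathematics Subject Classification (2020)}. 37D45, 37G35, 37H15, 37H20, 60H10.
\end{abstract}

\section{Introduction}
We study a family of stochastic differential equations
\begin{equation}\label{model}
 \rmd X=f_a(X)\,\rmd t+\rmd W_t\,,\qquad X\in\R^d\,,\quad d\ge2\,,
\end{equation}
where $W$ is a standard Brownian motion, $a$ is a finite-dimensional parameter close to $0$, and $(a,x)\mapsto f_a(x)$ is smooth. The drift is dissipative: for some $p>1$ and $c,C>0$,
\begin{equation}\label{diss}
 \langle f_a(x),x\rangle\le C-c|x|^{p+1}\,,\qquad \|D^jf_a(x)\|\le C(1+|x|)^{p-j}\quad\text{for } j=0,1,2\,.
\end{equation}
The basic example is the sheared limit cycle given by the Hopf normal form
\begin{equation}\label{hopf}
 \rmd z=\big((\alpha+i\beta)z-(1+ib)|z|^2z\big)\,\rmd t+\sigma\,\rmd W_t\,,\qquad z\in\mathbb C\,,\quad\sigma>0\,,
\end{equation}
which takes the form \eqref{model} in the variable $z/\sigma$.

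Let $\varphi^a_t=\varphi^a(t,\omega)$ be the cocycle generated by \eqref{model} over the Wiener shift $\theta_t$. There is a unique stationary measure $\mathsf m_a$, with Lyapunov exponents $\lambda_1(a)\ge\dots\ge\lambda_d(a)$. The \emph{random set attractor} and the \emph{sample measure} carried by it are
\[
 A_a(\omega)=\bigcap_{t>0}\overline{\varphi^a(t,\theta_{-t}\omega)\R^d}\,,\qquad
 \mu_a(\omega)=\lim_{n\to\infty}\varphi^a(n,\theta_{-n}\omega)\,\mathsf m_a\,.
\]
We ask what happens to these objects when $\lambda_1$ changes sign.

We call $f_0$ \emph{irreducible} if the matrices $Df_0(x)$, $x\in\R^d$, have no common invariant subspace other than $\{0\}$ and $\R^d$. Equivalently, no linear change of variables turns the equation into a skew product. A \emph{state} is a pair $(K,\nu)$ of a compact set and a probability measure on it, and states carry the product of the Hausdorff and weak topologies. A state is \emph{proper} if $K$ is connected and $\nu$ has no atoms. A \emph{test function} is a continuous function on states such that $|g(K,\nu)|\le C(\diam K)^\kappa$ for some $C$ and some $\kappa\in(0,1]$.

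\begin{theorem}\label{main}
Consider \eqref{model} under condition \eqref{diss}, and suppose that $\lambda_1(0)=0$. If $d\ge3$, suppose also that $f_0$ is irreducible. Then $t^{-1/2}\log\|D\varphi^0_t(x)\|$ converges in law to a centred Gaussian whose variance $V$ is positive and independent of $x$. For $a$ close to $0$, almost surely, $A_a$ is a singleton if $\lambda_1(a)\le0$ and $(A_a,\mu_a)$ is proper if $\lambda_1(a)>0$. Moreover, the following holds as $a\to0$ through parameters with $\lambda:=\lambda_1(a)>0$.
\begin{enumerate}
\item[(i)] \emph{(Incipient attractor.)} There is a $\sigma$-finite measure $\bN$ on proper states, stationary for the critical flow $\varphi^0$, such that for every test function $g$ and every proper state $(K,\nu)$,
\begin{equation}\label{twolimits}
 \lim_{a\to0}\frac{\E\,g(A_a,\mu_a)}{\lambda}=\bN(g)=\lim_{t\to\infty}\sqrt{\frac{\pi}{2Vt}}\int_0^t\E\,g(\varphi^0_sK,\varphi^0_s\nu)\,\rmd s\,.
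\end{equation}
We have $\bN(\diam K>\delta)\sim\frac2V\log\frac1\delta$ as $\delta\to0$. For $\bN$-almost every state, $K$ has Hausdorff and box dimension one and infinite length.
\item[(ii)] \emph{(Intermittency.)} The process $t\mapsto-\lambda\log\diam A_a(\theta_{t/\lambda^2}\omega)$ converges in law in $C[0,\infty)$ to the stationary reflected Brownian motion on $[0,\infty)$ with drift $-1$ and variance $V$. In particular, $-\lambda\log\diam A_a$ is asymptotically exponential with mean $V/2$.
\item[(iii)] \emph{(Entropy and dimension.)} There is a constant $C$ such that the topological entropy and the upper box dimension of the attractor almost surely satisfy
\[
 \lambda\le h_{\rm top}(A_a)\le C\lambda\,,\qquad 1+\lambda/C\le\overline{\dim}_B\,A_a\le1+C\lambda\,.
\]
\end{enumerate}
\end{theorem}

The second limit in \eqref{twolimits} involves only $f_0$. Hence the newborn attractor is the same for all unfoldings of a given critical system. The choice $g=\diam K$ yields two critical exponents with a universal ratio of amplitudes.

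\begin{corollary}\label{cor}
With $c_*=\bN(\diam K)\in(0,\infty)$, we have
\[
 \E\diam A_a\sim c_*\lambda\quad\text{as }a\to0\,,\qquad \E\diam\varphi^0_t(\R^d)\sim c_*\sqrt{\frac V{2\pi t}}\quad\text{as }t\to\infty\,.
\]
\end{corollary}

Just after the bifurcation, the attractor is exponentially small in $1/\lambda$ most of the time. It has macroscopic size during a fraction of time of order $\lambda$, and $\bN$ describes its shape during these bursts. The name \emph{incipient} is borrowed from Kesten's incipient infinite cluster \cite{kesten}, which is likewise both a supercritical and a critical limit.

The existence of the transition is by now well established. After the numerical work of Lin \& Young \cite{ly08}, Engel, Lamb \& Rasmussen \cite{elr} proved that $\lambda_1$ changes sign for a solvable limit cycle on the cylinder. They presented this example as a step towards a bifurcation theory of random dynamical systems, and asked for a description of the chaotic attractor. For \eqref{hopf}, the exponent is negative for small shear \cite{delr}, and positivity for large shear is due to Chemnitz \& Engel \cite{ce} and Baxendale \cite{b25}; see \cite{bbps} for examples in high dimension. Synchronization for $\lambda_1<0$ is treated in \cite{b91,fgs}, and the entropy and dimension of sample measures for $\lambda_1>0$ in \cite{ly88a,ly88b}. These results concern the two phases separately.

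Less is known about the passage between them. Yu, Ott \& Chen \cite{yoc} observed intermittent bursts in the size of the attractor and explained them heuristically by a biased random walk; see also Pikovsky \cite{pik}. Part (ii) proves this picture for \eqref{model}. The earlier rigorous results that we know of on intermittency at the transition concern the distance between \emph{two trajectories}. Baxendale \& Stroock \cite{bs,b91} found an infinite stationary measure for the two-point motion at $\lambda_1=0$, under hypoellipticity and controllability assumptions. Goverse, Homburg \& Lamb \cite{ghl} did so for random circle endomorphisms, and list higher dimensions and the dependence on parameters among the open problems. The model for the normalization in \eqref{twolimits} is Baxendale's theorem \cite{b94} on the stationary measure of a \emph{single trajectory} near a fixed point that loses stability. To our knowledge, no limit theorem for the attractor itself was available.

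The main difficulty is that the motion of a set is an infinite-dimensional Markov process driven by finite-dimensional noise, and at criticality this process is null recurrent. We show that it nevertheless forgets its initial condition. The critical flow stretches lengths by at most $e^{O(\sqrt t)}$, uniformly in space, while it contracts areas exponentially. A coupling places the image of the whole phase space in the middle of the image of any given continuum, and the contraction of areas then presses the first image onto the second.

The paper is structured as follows. Section~\ref{sec2} analyses the size of a set transported by the flow. We pass to random maps of a ball in Subsection~\ref{sub21}, deduce the non-degeneracy we need in Subsection~\ref{sub22}, derive a Furstenberg--Khasminskii formula for sets in Subsection~\ref{sub23}, and draw its consequences in Subsection~\ref{sub24}. In Section~\ref{sec3} we construct the incipient attractor and prove Theorem~\ref{main}. Section~\ref{sec4} lists what remains open.

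\section{Analysis of the size of transported sets}\label{sec2}
We work under the assumptions of Theorem~\ref{main}. The parameter $a$ is mostly suppressed. Constants are uniform for $a$ in a neighbourhood of $0$, which we shrink finitely many times. We write $r(K)=\diam K$ and call $K$ \emph{non-degenerate} if $r(K)>0$.

\subsection{Reduction to random maps of a ball}\label{sub21}
Fix $\gamma<\frac12$ so close to $\frac12$ that $q:=(p-1)/(1+\gamma(p-1))<2$. Let $N_k$ be one plus the $\gamma$-H\"older seminorm of the driving path $\omega$ on $[k-1,k]$.

\begin{lemma}\label{down}
With $R=N_1^{q/(p-1)}$, we have $|\varphi_t(x)|\le C\max\{R,\min\{|x|,t^{-1/(p-1)}\}\}$ for $0<t\le1$.
\end{lemma}
\begin{proof}
Let $k=R^{p-1}$ and
\[
 Z_t=\int_0^te^{-k(t-s)}\rmd\omega_s=e^{-kt}\omega_t+k\int_0^te^{-k(t-s)}(\omega_t-\omega_s)\,\rmd s\,.
\]
Then $|Z_t|\le CN_1k^{-\gamma}=CR$. The difference $Y=X-Z$ solves $\dot Y=f(Y+Z)+kZ$. By \eqref{diss}, $\langle\dot Y,Y\rangle\le-\frac c2|Y|^{p+1}$ whenever $|Y|\ge C'R$, and the claim follows by comparison.
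\end{proof}

Let $B_0$ be a closed ball about $0$ that contains $\varphi_1(\R^d)$ whenever $N_1\le2$. For a large threshold $N_*$, to be fixed in Proposition~\ref{props}, call an integer time $k$ \emph{calm} if $N_k\le N_*$. Let $B$ be a closed ball about $0$ of radius $CN_*^{q/(p-1)}$, such that $\frac12B$ contains $B_0$ and contains $\varphi_1(\R^d)$ whenever $1$ is calm. Let $\tau_0=0$, let $\tau=\tau_1<\tau_2<\dots$ be the positive calm times, and put $\bar\tau=\E\tau$. The maps
\[
 F_j=\varphi(\tau_j-\tau_{j-1},\theta_{\tau_{j-1}}\omega):B\to\tfrac12B
\]
are independent copies of $F=F_1$. We write $\Phi_n=F_n\circ\dots\circ F_1$, and $\|\cdot\|_\infty$ denotes a supremum over $B$.

Put $M=\exp\big(C(N_*^q+N_1^q+\dots+N_\tau^q)\big)$, where $C$ is large and independent of $N_*$. By Lemma~\ref{down} and Gronwall's inequality, for all $a$, all $t\le\tau$ and $x,x'\in B$,
\begin{equation}\label{bilip}
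 M^{-1}|x-x'|\le|\varphi_tx-\varphi_tx'|\le M|x-x'|\,,\qquad\|D^2\varphi_t\|_\infty\le M\,.
\end{equation}
Since $q<2$, Fernique's theorem gives $\E[e^{4CN_1^q};N_1>N_*]<1$ for large $N_*$. Summing over the values of $\tau$, we get $\E M^4<\infty$. The copy of $M$ belonging to $F_j$ is denoted by $M_j$. It is bounded by a constant when $\tau_j-\tau_{j-1}=1$.

Let $\hat\PP$ be $\PP$ conditioned on $0$ being calm. Under $\hat\PP$, the earlier calm times define further independent maps $F_0,F_{-1},\dots$, and $A=\bigcap_jF_0\circ\dots\circ F_{-j}(B)$ is a continuum. The state $(A,\mu)$ is independent of the future noise, and its law is stationary under $F$. Kac's formula gives
\begin{equation}\label{kac}
 \E\,g(A,\mu)=\frac1{\bar\tau}\,\hat\E\,\tilde g(A,\mu)\,,\qquad\text{where }\ \tilde g(K,\nu):=\E\int_0^\tau g(\varphi_tK,\varphi_t\nu)\,\rmd t\,.
\end{equation}

\subsection{Consequences of dissipativity and irreducibility}\label{sub22}
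In this subsection $f=f_0$. We first show that the noise can contract large sets, a property that appears as a hypothesis in \cite{fgs}.

\begin{lemma}\label{collapse}
There is an event of positive probability on which, for all $a$ close to $0$, the map $\varphi_1$ sends $B_0$ into itself with Lipschitz constant at most $\frac12$.
\end{lemma}
\begin{proof}
For a positive semidefinite matrix $Q$ of trace one, let $\xi_Q$ be a centred Gaussian vector with covariance $L^2Q$. Integration by parts and Jensen's inequality give
\[
 L^2\tr\big(Q\,\E Df(\xi_Q)\big)=\E\langle f(\xi_Q),\xi_Q\rangle\le C-cL^{p+1}\,.
\]
We apply the minimax theorem to $\tr(QJ)$, with $J$ in the convex hull of the matrices $\E Df(\xi_Q)$. For large $L$ it yields a finite mixture $\xi$ of these Gaussians such that $\langle\E Df(\xi)v,v\rangle\le-\frac c2L^{p-1}$ for all unit vectors $v$. For $y\in B_0$ we have $\|\E Df(y+\xi)-\E Df(\xi)\|\le C(1+L^{p-2})$. So, for large $L$, $\langle\E Df(y+\xi)v,v\rangle\le-2$ on $B_0$.

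Approximating the law of $\xi$ by an occupation measure, we find a smooth $1$-periodic path $\zeta$ with $\zeta(0)=0$ such that $\bar f(y)=\int_0^1f(y+\zeta(s))\,\rmd s$ satisfies $\langle D\bar f(y)v,v\rangle\le-1$ on $B_0$. Drive the equation by $\omega(t)=\zeta(kt)-t\bar f(0)$, $k\in\mathbb N$. Then $Y=X-\zeta(kt)$ solves $\dot Y=f(Y+\zeta(kt))-\bar f(0)$. By averaging, $\varphi_1$ converges in $C^1(B_0)$ as $k\to\infty$ to the time-one map of $\bar f-\bar f(0)$. That map fixes $0$ and is $e^{-1}$-Lipschitz on $B_0$. A small uniform neighbourhood of $\omega$, for one large $k$, is the required event.
\end{proof}

The next lemma uses Cartan's classification \cite{kn,ss} in the following form. \emph{If an irreducible Lie algebra $\mathfrak k\subset\mathfrak{gl}_d(\mathbb C)$ contains all Jacobians of a non-zero homogeneous cubic map, that is, if its second prolongation is non-zero, then $\mathfrak k$ is $\mathfrak{gl}_d$, $\mathfrak{sl}_d$, $\mathfrak{sp}_d$ or $\mathfrak{sp}_d\oplus\mathbb CI$.}

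\begin{lemma}\label{algebra}
The field $f$ is irreducible also when $d=2$. Its divergence is not constant, and the Lie algebra $\mathfrak g$ generated by its Jacobians is $\mathfrak{gl}_d(\R)$.
\end{lemma}
\begin{proof}
Let $d=2$ and let $f$ be reducible. After a rotation, its second component $f^2$ depends on $x_2$ only, and the exponents are $\int\partial_1f^1\rmd\mathsf m$ and $\int\partial_2f^2\rmd\mathsf m$. Let $u$ be the density of $\mathsf m$ and $I_i=\int(\partial_iu)^2/u>0$. The stationary Fokker--Planck equation gives $\int\dive f\,\rmd\mathsf m=-\frac12(I_1+I_2)$, see \cite{br}. In the same way $\int\partial_2f^2\rmd\mathsf m=-\frac12I'$, where $I'>0$ is the Fisher information of the second marginal. Since $I'\le I_2$ by Cauchy--Schwarz, both exponents are negative. This contradicts $\lambda_1(0)=0$.

Now let $d\ge2$. By Lemma~\ref{down}, the noise-free time-one map is injective and has bounded image. So it does not have constant Jacobian determinant, and $\dive f$ is not constant. By Liouville's theorem it is not holomorphic for any linear complex structure on $\R^d$. Hence $\mathfrak g$ commutes with no complex structure, and its complexification $\mathfrak k$ is irreducible.

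If $f$ were a polynomial of degree at most two, then $\langle f(x),x\rangle+\langle f(-x),-x\rangle=O(|x|^2)$, contrary to \eqref{diss}. So for some $x$ the cubic map $y\mapsto D^3f(x)[y,y,y]$ is non-zero. Its Jacobians are second derivatives of the $\mathfrak g$-valued function $Df$, and so they lie in $\mathfrak g$. Thus Cartan's classification applies. The algebras $\mathfrak{sl}_d$ and $\mathfrak{sp}_d$ would give $\dive f=0$. Suppose $d\ge4$ and $\mathfrak k=\mathfrak{sp}_d\oplus\mathbb CI$, with symplectic form $\Omega$. Then the Lie derivative $L_f\Omega=\frac2d(\dive f)\,\Omega$ is closed, which forces $\dive f$ to be constant. For $d=2$ this last algebra is $\mathfrak{gl}_2$. Hence $\mathfrak k=\mathfrak{gl}_d(\mathbb C)$.
\end{proof}

We write an unordered pair of points as $\{x\pm\frac r2v\}$ with $|v|=1$, and use the coordinates $z=(x,[v])\in\R^d\times\R P^{d-1}$ and $r$. The flow maps $(z,r)$ to $(z_t,re^{\sigma_t})$, where $e^{\sigma_t}$ and the new direction are the length and the direction of $\int_{-1/2}^{1/2}D\varphi_t(x+srv)v\,\rmd s$. This extends smoothly to $r=0$, where it describes the linearized flow. Let $\mathcal C_m$ be the event that $1,\dots,m$ are calm.

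\begin{lemma}\label{minor}
We have $\lambda_2(0)<\lambda_1(0)$. Moreover, there are a non-empty open set $O\subset B_0\times\R P^{d-1}$, an open interval $I$, integers $T,m$ and $c>0$ such that, for small $|a|$ and $r\ge0$ and all large $N_*$,
\begin{enumerate}
\item[(a)] $\PP\big((z_T,\sigma_T)\in\cdot\,;\ \mathcal C_T\big)\ge c\Leb|_{O\times I}$ for all $z\in O$,
\item[(b)] $\PP(z_m\in O;\ \mathcal C_m)\ge c$ for all $z\in B_0\times\R P^{d-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: a regular loop.} Every piecewise smooth path $X$ is a trajectory, namely for $\omega_t=X_t-X_0-\int_0^tf(X_s)\,\rmd s$. For a loop $X$ at $0$, let $J_t$ solve $\dot J_t=Df(X_t)J_t$ with $J_0$ the identity, and let $J(X)$ be its final value. Put
\[
 \mathfrak r(X)=\operatorname{span}\{J_t^{-1}\,\partial_iDf(X_t)\,J_t:\ t,\ i\}\,.
\]
Under variations of $X$ with fixed ends, $J(X)^{-1}\delta J(X)$ ranges over $\mathfrak r(X)$. For $X$ followed by $X'$ we have $\mathfrak r(XX')=\mathfrak r(X)+J(X)^{-1}\mathfrak r(X')J(X)$.

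Take $X$ for which $\mathfrak h=\mathfrak r(X)$ has maximal dimension. Then $\mathfrak r(X')\subset J(X)\mathfrak hJ(X)^{-1}$ for every loop $X'$, and the case $X'=X$ shows that the right-hand side is $\mathfrak h$. Applying this to $X'X$, we see that $\mathfrak h$ is invariant under conjugation by every $J(X')$. Consider loops that move quickly to $x$, wait for a time $t$, and return quickly. In the limit they show that $\mathfrak h$ contains $\partial_iDf(x)$ and is invariant under conjugation by $e^{tDf(x)}$. By Lemma~\ref{algebra}, $\mathfrak h$ is an ideal of $\mathfrak{gl}_d(\R)$, and it contains all $Df(x)-Df(0)$. These matrices are neither all traceless nor all scalar, so $\mathfrak h=\mathfrak{gl}_d(\R)$. We call such a loop \emph{regular}. Waiting at $0$ makes its duration an integer.

The matrices of regular loops of integer duration form a non-empty open semigroup. It contains a matrix with distinct eigenvalues whose arguments are rational multiples of $\pi$. Taking a power and perturbing it, we obtain a regular loop, of duration $T$, whose matrix $G$ is \emph{proximal}: it has a simple eigenvalue of strictly largest modulus. Let $v_*$ be the corresponding eigenvector. The loop fixes $z_*=(0,[v_*])$.

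\emph{Step 2: minorization.} At the driving path of this loop, $\omega\mapsto(\varphi_T(0),D\varphi_T(0))$ is a submersion along a finite-dimensional space $\mathbb H$ of piecewise smooth paths. Hence so is $\omega\mapsto(z_T,\sigma_T)$ for $(a,z,r)=(0,z_*,0)$. Write $W$ as the sum of a non-degenerate Gaussian vector in $\mathbb H$ and an independent remainder. With positive probability the remainder is uniformly close to that of our driving path and has bounded H\"older norm. Conditioning on it and using the inverse function theorem with parameters, we obtain (a) for a neighbourhood $O$ of $z_*$. In the same way, there are neighbourhoods $O_1$ of $0$ and $O_2$ of $G$ with
\begin{equation}\label{split}
 \PP\big((\varphi_Tx,D\varphi_T(x))\in\cdot\big)\ge c\Leb|_{O_1\times O_2}\quad\text{for all }x\in O_1\,.
\end{equation}

For (b), move from $x$ straight to $0$ in unit time. Then follow a small perturbation of the loop, chosen so that the direction ends outside the $G$-invariant hyperplane complementary to $v_*$. Then repeat the loop $k$ times. For all large $k$ this leads into $O$, uniformly on a neighbourhood of $z$. Compactness gives a common $k$, and continuity in $(a,z,r,\omega)$ gives (b).

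\emph{Step 3: simplicity.} The chain $\varphi_{nT}(x)$ is positive Harris recurrent. Nummelin splitting \cite{mt} based on \eqref{split} gives regeneration steps, at which the new point and the Jacobian of the step are drawn independently and uniformly from $O_1$ and $O_2$. The products of Jacobians over the regeneration cycles are then i.i.d. They have a finite logarithmic moment by Kac's formula, and their support contains $O_2$. So the semigroup they generate is strongly irreducible and contains a proximal matrix. Under these conditions the Guivarc'h--Raugi theorem \cite[Theorem III.6.1]{bl} states that the top exponent is simple.
\end{proof}

\begin{proposition}\label{props}
For a sufficiently large $N_*$, fixed from now on, and $a$ close to $0$, the following hold.
\begin{enumerate}
\item[(P1)] For each $\epsilon>0$ there are $m$ and $c>0$ such that $\PP(r(\Phi_mB)\le\epsilon;\ \mathcal C_m)\ge c$.
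\item[(P2)] The chain $(\Phi_nx,[D\Phi_n(x)v])$ on $B\times\R P^{d-1}$ converges to its stationary law exponentially fast in total variation, uniformly in $a$ and the initial point.
\item[(P3)] There is $m$ such that $\sup_{x\in B}\E\log\|\wedge^2D\Phi_m(x)\|\le-2$.
\item[(P4)] At $a=0$, any two non-empty absorbing Borel sets for the motion of unordered pairs of distinct points intersect. Also, there is no $(x,v)$ for which the variables $\log|D\Phi_n(x)v|$ are uniformly bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
A first step with $N_1\le2$ maps $B$ into $B_0$. Repeating the event of Lemma~\ref{collapse} then gives (P1). Applying instead Lemma~\ref{minor}(b) and (a) with $r=0$ gives Doeblin's condition, and hence (P2).

Let $a=0$. The stationary law $\hat{\mathsf m}$ of $\Phi_nx$ is the law of the stationary solution at time $0$ given that $0$ is calm, so $\hat{\mathsf m}\le C\mathsf m$. Hence $e_n=\int\E\log\|\wedge^2D\Phi_n\|\,\rmd\hat{\mathsf m}$ satisfies $e_n/n\to\bar\tau(\lambda_1+\lambda_2)<0$. By (P2),
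\[
 \E\log\|\wedge^2D\Phi_{j+n}(x)\|\le Cj+Ce^{-cj}n+e_n\,.
\]
Choosing $j$ and then $n$ large, and using continuity in $a$, we get (P3).

On the event in (P1) the distance of a pair becomes arbitrarily small, and changes by a bounded factor at each step. So a non-empty absorbing set contains, for each small $r$, a pair at a distance in $[r/C,r]$. By Lemma~\ref{minor}(b), it also contains a pair $(z,e^s)$ with $z\in O$ and $|s-\log r|\le C'$, where $C'$ depends neither on $r$ nor on the set. Fix $j$ with $j|I|>2C'$ and take $r$ small. Iterating Lemma~\ref{minor}(a), we see that the set contains almost every pair $(z',e^{s'})$ with $z'\in O$ and $s'\in s+jI$. Any two such boxes overlap. The same iteration with $r=0$ and $j\to\infty$ proves the last claim.
\end{proof}

\subsection{A Furstenberg--Khasminskii formula for sets}\label{sub23}
Let $\hl$ be the stationary mean of $\log|DF(x)v|$. By (P2),
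\begin{equation}\label{mean}
 \big|\E\log|D\Phi_n(x)v|-n\hl\big|\le C\quad\text{for all }x\in B,\ |v|=1\,,
\end{equation}
and $n^{-1}\log|D\Phi_n(x)v|\to\hl$ almost surely. Thus $\hl=\bar\tau\lambda_1(a)$, and $\hl$ is continuous in $a$.

For a compact set $S$ write $|S|=\max_{w\in S}|w|$. Let $\mathcal Y$ be the compact space of pairs $y=(x,S)$, where $x\in B$ and $S$ is compact, convex and symmetric with $|S|=1$. Its metric is $|x-x'|+d_H(S,S')$. We define
\[
 F\cdot y=\Big(Fx,\frac{DF(x)S}{|DF(x)S|}\Big)\,,\qquad\xi(F,y)=\log|DF(x)S|\,,\qquad Qg(y)=\E\,g(F\cdot y)\,.
\]
By \eqref{bilip}, both $F\cdot y$ and $\xi(F,y)$ are $3M^2$-Lipschitz in $y$. The next proof follows Le Page's contraction argument for random matrices \cite[Chapter V]{bl}.

\begin{lemma}\label{poisson}
For every H\"older function $g$ on $\mathcal Y$ there is a constant $\bar g$ with $|Q^ng-\bar g|\le Ce^{-cn}$, and $\sum_{n\ge0}(Q^ng-\bar g)$ is H\"older. All constants and exponents depend only on the H\"older exponent and norm of $g$.
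\end{lemma}
\begin{proof}
When $S$ is a segment, the first claim is (P2). For general $S$, choose a unit vector $v\in S$ and put
\[
 \delta_n=\|\wedge^2D\Phi_n(x)\|\,/\,|D\Phi_n(x)v|^2\,.
\]
The normalized image of $S$ lies within $\delta_n$ of the line through $D\Phi_n(x)v$. So the chains started from $(x,S)$ and $(x,[-v,v])$ are at most $2\delta_n$ apart at time $n$. The quantity $\delta_n$ is submultiplicative along the projective chain. By (P3) and \eqref{mean}, there is $m$ with $\E\log\delta_m\le-1$ for all $(x,v)$ and small $|a|$. Since $|\log\delta_m|\le4\sum_{j\le m}\log M_j$, we have $\E\delta_m^s\le1-s/2$ for small $s>0$. Hence $\E\delta_n^s\le Ce^{-cn}$, which proves the first claim. The second follows by summing the bound $|Q^ng(y)-Q^ng(y')|\le C\min\{e^{-cn},C^n\dist(y,y')^\alpha\}$, where $\alpha$ is the exponent of $g$.
\end{proof}

Applying the lemma twice, we define
\begin{align*}
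 \psi&=\sum_{n\ge0}\big(Q^n\E\xi(F,\cdot)-\hl\big)\,,&\Delta(F,y)&=\xi(F,y)+\psi(F\cdot y)-\psi(y)-\hl\,,\\
 w(y)&=\E\Delta(F,y)^2\,,\quad\hV=\bar w\,,&\chi&=\sum_{n\ge0}(Q^nw-\hV)\,.
\end{align*}
Then $\E\Delta(F,y)=0$ and $w+Q\chi-\chi=\hV$. The functions $\psi,w,\chi$ are uniformly H\"older with some exponent $\eta\in(0,1]$. Since the series converge uniformly, these functions and $\hV$ are continuous in $a$. At $a=0$, along the chain $y_k$ started from $(x,S)$,
\begin{equation}\label{mart}
 \log|D\Phi_n(x)S|=\sum_{k<n}\Delta(F_{k+1},y_k)+O(1)\,.
\end{equation}
If $\hV$ were zero, the sum would vanish under the stationary law on segments, contrary to (P4). So $\hV\ge c>0$ for small $|a|$. The martingale functional central limit theorem, with $S$ the unit ball, and the time change $\tau_n\sim\bar\tau n$ give the first assertion of Theorem~\ref{main}, with
\[
 V=\hV(0)/\bar\tau\,.
\]

We turn to the nonlinear motion. For a compact set $K\subset B$, let $x(K)\in\conv K$ be the centre of the smallest ball containing $K$. If $K$ is non-degenerate, put
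\[
 y(K)=\Big(x(K),\frac{\conv(K-K)}{r(K)}\Big)\,,\qquad U(K)=C_0-\log r(K)-\psi(y(K))\,,
\]
where $C_0$ is chosen so that $U\ge0$. Let $Pg(K)=\E\,g(FK)$. For $x,x'\in K$ we have $|Fx-Fx'-DF(x(K))(x-x')|\le Mr^2$, and also $|x(FK)-Fx(K)|\le Mr$. Therefore $y(FK)$ and $\log(r(FK)/r(K))$ differ from $F\cdot y(K)$ and $\xi(F,y(K))$ by $O(M^2r)$. The increment $\delta U=U(FK)-U(K)$ thus satisfies
\begin{equation}\label{incr}
 \delta U=-\hl-\Delta(F,y(K))+O(M^2r^\eta)\,,\qquad|\delta U|\le\log M+C\,.
\end{equation}
Taking expectations, we get
\begin{equation}\label{fk}
 PU-U=\ell-\hl\,,\qquad|\ell|\le Cr^\eta\,,
\end{equation}
where the first equation defines $\ell$. Extended by $0$ to singletons, $\ell$ is continuous in $(a,K)$. Its sums along trajectories play the role of a local time at macroscopic size.

\begin{lemma}\label{ito}
For $h\in C^3[0,\infty)$, put $H=h(U)+\frac12h''(U)\chi(y)$ and $h_3(u)=\sup_{u'\ge0}e^{-|u-u'|}|h'''(u')|$. Then
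\[
 PH-H=h'(U)(\ell-\hl)+\tfrac12h''(U)\big(\hV+\hl^2+O(r^\eta)\big)+O(h_3(U))\,.
\]
\end{lemma}
\begin{proof}
Expand $h$ to second order and $h''$ to order zero. The remainders are $O\big((|\delta U|+|\delta U|^3)e^{|\delta U|}h_3(U)\big)$, with expectation $O(h_3(U))$. By \eqref{incr}, $\E(\delta U)^2=w+\hl^2+O(r^\eta)$. Finally, $\E\chi(y(FK))=Q\chi(y(K))+O(r^\eta)$.
\end{proof}

\subsection{Estimates for diameters and derivatives}\label{sub24}
Write $K_n=\Phi_nK$. Since $Ur^\eta$ is bounded, \eqref{incr} and \eqref{fk} give
\begin{equation}\label{square}
 PU^2-U^2\le C-2\hl U\,.
\end{equation}

\begin{proposition}\label{size}
Let $\kappa>0$.
\begin{enumerate}
\item[(a)] If $\hl\ge0$, then $\sum_{k<n}\E\,r(K_k)^\kappa\le C_\kappa(\sqrt n+\hl n)$ for every compact $K\subset B$.
\item[(b)] A stationary law on non-degenerate sets can exist only if $\hl>0$. Every such law satisfies
\[
 \E\ell=\hl\,,\qquad\E r^\kappa\le C_\kappa\hl\,,\qquad\E U\le C/\hl\,.
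\]
\end{enumerate}
\end{proposition}
\begin{proof}
We may take $\kappa<\eta$ small. By Lemma~\ref{ito} with $h(u)=u+e^{-\kappa u}$, there is $H_0$ such that $PH-H\ge cr^\kappa-\hl^+$ on $\{H\ge H_0\}$. Hence $G_0=(H-H_0)^+$ satisfies $PG_0-G_0\ge cr^\kappa\one_{H\ge H_0}-\hl^+$ everywhere. By (P1) and \eqref{bilip}, $P^m(r^\kappa\one_{H\ge H_0})\ge c'r^\kappa$ for some $m$. So $G=P^mG_0$ satisfies
\begin{equation}\label{sub}
 |G-U|\le C_\kappa\,,\qquad PG-G\ge c_\kappa r^\kappa-\hl^+\,.
\end{equation}
If $\hl\ge0$, then \eqref{square} gives $\E U(K_n)\le U(K)+C\sqrt n$. Summing \eqref{sub} proves (a).

Under a stationary law, an integrable increment $G(K_1)-G(K_0)$ has mean zero, as one sees by truncating $G$. We apply this to \eqref{sub} and \eqref{fk}. The bound on $\E U$ follows from \eqref{square} by the comparison theorem \cite[Theorem 14.3.7]{mt}.
\end{proof}

\begin{proposition}\label{dich}
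Almost surely, $A$ is a singleton if $\hl\le0$, and $(A,\mu)$ is proper if $\hl>0$.
\end{proposition}
\begin{proof}
The flow is injective, so the event $r(A)>0$ is shift invariant and has probability $0$ or $1$. For $\hl\le0$ it is excluded by Proposition~\ref{size}(b). Let $\hl>0$. Summing \eqref{fk} gives $C\sum_{k<n}\E\,r(\Phi_kB)^\eta\ge\hl n-U(B)$. Since $\E\,r(\Phi_kB)^\eta\to\hat\E\,r(A)^\eta$, the attractor is non-degenerate.

In the definition of $\mu$, let the initial time lie one unit before a calm time. This shows that $\hat\E[\mu\otimes\mu]$ is the weak limit of the laws of the two-point motion, started from a random pair of distinct points. For each such pair, \eqref{square} gives $\limsup_nn^{-1}\sum_{k<n}\PP(U(K_k)>L)\le C/(\hl L)$. By Fatou's lemma the limit does not charge the diagonal, so $\mu$ has no atoms.
\end{proof}

\begin{proposition}\label{rbm}
Let $\epsilon\to0$ and $a\to0$, where $a=0$ is allowed, with $\hl\ge0$ and $\hl/\epsilon\to\beta<\infty$. Suppose that $K$ is independent of the maps and that $\epsilon U(K)$ converges in law. Then $\epsilon U(K_{\lfloor t/\epsilon^2\rfloor})$ converges in the Skorokhod space to reflected Brownian motion with drift $-\beta$ and variance $\hV(0)$.
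\end{proposition}
\begin{proof}
The functions $h\in C_c^\infty[0,\infty)$ with $h'(0)=0$ form a core for the generator $\mathcal Lh=-\beta h'+\frac12\hV(0)h''$ of this process. Apply Lemma~\ref{ito} to $h(\epsilon\,\cdot)$. Since $|h'(\epsilon U)\ell|\le C\epsilon Ur^\eta\le C\epsilon r^{\eta/2}$, we obtain, uniformly in $K$,
\[
 H=h(\epsilon U)+O(\epsilon^2)\,,\qquad\epsilon^{-2}(PH-H)=\mathcal Lh(\epsilon U)+o(1)+O(r^{\eta/2})\,.
\]
The right-hand sides are bounded, and $\epsilon^2\sum_{k\le t/\epsilon^2}\E\,r(K_k)^{\eta/2}\to0$ by Proposition~\ref{size}(a). By the perturbed test function method \cite[Sections 3.9 and 4.8]{ek}, the processes are tight and every limit solves the well-posed martingale problem for $\mathcal L$.
\end{proof}

At $a=0$, put $\Sigma_n=\sum_{k<n}P^k$ and $s_n=\sqrt{2\hV n/\pi}$. For non-degenerate $K$, the variable $U(K_n)/\sqrt n$ converges in law to the modulus of a centred Gaussian of variance $\hV$, and it is bounded in $L^2$ by \eqref{square}. Since $\Sigma_n\ell=P^nU-U$, we have
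\begin{equation}\label{loc}
 \Sigma_n\ell/s_n\to1\ \text{ pointwise on }\{r>0\}\,,\qquad\Sigma_nr^\kappa\le C_\kappa s_n\ \text{ everywhere}\,.
\end{equation}

The set $\Phi_kB$ is usually tiny, so all points see nearly the same derivatives. This gives bounds that are uniform in space.

\begin{proposition}\label{deriv}
Let $\hl\ge0$.
\begin{enumerate}
\item[(a)] $\E\max_{0\le k\le n}\log\|D\Phi_k\|_\infty\le C(\sqrt n+\hl n)$.
\item[(b)] There is $m_0$, independent of $a$, such that $\E\log\|\wedge^2D\Phi_{m_0}\|_\infty\le-1$.
\item[(c)] At $a=0$, with probability $1-O(n^{-2})$ we have $\|D\Phi_k\|_\infty+\|D^2\Phi_k\|_\infty\le\exp(n^{0.51})$ for all $k\le n$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $K_k=\Phi_kB$. Let $S_0$ be the unit ball and $S_{k+1}=\conv\bigcup_{x\in K_k}DF_{k+1}(x)S_k$, so that $\|D\Phi_k\|_\infty\le|S_k|$. The set $S_{k+1}$ is within Hausdorff distance $M_{k+1}r(K_k)|S_k|$ of $DF_{k+1}(x(K_k))S_k$. Put $y_k=(x(K_k),S_k/|S_k|)$. As in \eqref{incr}, the increments of $\log|S_k|+\psi(y_k)$ are
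\[
 \hl+\Delta(F_{k+1},y_k)+O\big(M_{k+1}^2r(K_k)^\eta\big)\,.
\]
Now use Doob's inequality and Proposition~\ref{size}(a).

(b) By (P3) and dominated convergence, $\E\log\sup_{x\in K}\|\wedge^2D\Phi_m(x)\|\le-1+Cr(K)$ for all compact $K\subset B$. Summing along the sets $\Phi_{jm}B$ at $a=0$, we get $\E\log\|\wedge^2D\Phi_{km}\|_\infty\le-k+C\sqrt{km}$. Fix a large $k$ and use continuity in $a$.

(c) By (a), the probability that $\log\|D\Phi_k\|_\infty$ exceeds $2C\sqrt n$ within $n$ steps is at most $\frac12$. Restart the composition each time this happens. The probability of $j$ restarts within $n$ steps is at most $2^{-j}$. Take $j=\lceil n^{0.005}\rceil$ and a union bound over the initial time. Outside an event of probability $O(n^{-2})$, all $M_k\le e^{\sqrt n}$, and all compositions $\Phi_{i,k}=F_k\circ\dots\circ F_{i+1}$ with $i\le k\le n$ have derivative at most $\exp(Cn^{0.505})$. Finally, $\|D^2\Phi_k\|_\infty\le\sum_{i\le k}\|D\Phi_{i,k}\|_\infty M_i\|D\Phi_{i-1}\|_\infty^2$.
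\end{proof}

\section{Bifurcation from a random equilibrium to a random strange attractor}\label{sec3}

\subsection{Merging of continua at the critical parameter}
In this subsection $a=0$. We first show that a nearly linear map which strongly contracts areas is almost determined by one of its components.

\begin{lemma}\label{flat}
Let $\Psi$ be $C^1$ on the closed ball $B(x_0,2\rho)$, with $s=\|D\Psi(x_0)\|>0$. Suppose that $\|D\Psi-D\Psi(x_0)\|\le s/4$ and $\|\wedge^2D\Psi\|\le\delta$ on this ball. Choose unit vectors with $D\Psi(x_0)v=se$, and put $u=\langle e,\Psi\rangle$. Then
\[
 |\Psi x-\Psi x'|\le2|u(x)-u(x')|+8\rho\delta/s\quad\text{for all }x,x'\in B(x_0,\rho)\,.
\]
\end{lemma}
\begin{proof}
We have $|\nabla u-sv|\le s/4$. At any point, decompose a vector as $w=tv+w'$ with $Du\,w'=0$. Since $D\Psi w'\perp e$,
\[
 \tfrac34s\,|D\Psi w'|\le|D\Psi w'\wedge D\Psi v|\le\delta|w'\wedge v|\le\delta|w|\,.
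\]
Also $|t|\le\frac4{3s}|Du\,w|$ and $|D\Psi v|\le\frac54s$. Hence
\begin{equation}\label{cone}
 |D\Psi w|\le2|Du\,w|+2\delta|w|/s\,.
\end{equation}
The map $\Gamma x=x+\big((u(x)-u(x_0))/s-\langle v,x-x_0\rangle\big)v$ fixes $x_0$, and its derivative is within $\frac14$ of the identity. So it is a diffeomorphism onto a set containing $B(x_0,\frac32\rho)$, and this ball contains $\Gamma x$ and $\Gamma x'$. The preimage of the segment $[\Gamma x,\Gamma x']$ is a curve of length at most $4\rho$ along which $u$ is monotone. Integrate \eqref{cone} along it.
\end{proof}

\begin{proposition}\label{merge}
For every non-degenerate continuum $K\subset B$ and every $\epsilon>0$,
\[
 \sum_{k<n}\PP\big(d_H(\Phi_kK,\Phi_kB)>\epsilon\big)=o(\sqrt n)\,.
\]
\end{proposition}
By \eqref{loc}, the expected number of steps at which these sets are macroscopic is of order $\sqrt n$. So the two sets are close during almost all of those steps.
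\begin{proof}
Let $g(K)=\int_{\R^d}(e^{-\dist(x,K)}-e^{-|x|})\,\rmd x$. On compact subsets of $B$, this function has three properties. It satisfies $0\le g\le Cr$. If $K'$ lies in the $\delta$-neighbourhood of $K$, then $g(K')\le g(K)+C\delta$. If $K\subset K'$ and $d_H(K,K')>\epsilon$, then $g(K')-g(K)\ge c_\epsilon>0$. By the last property, it suffices to prove
\begin{equation}\label{goal}
 \Sigma_ng(B)\le\Sigma_ng(K)+o(\sqrt n)\,.
\end{equation}
This is a statement about laws, so we are free to drive $K$ and $B$ by different noises.

\emph{Step 1: the coupling.} Let $n_1,n_2,n_3$ be the integer parts of $n^{0.8},n^{0.9},n^{0.6}$. Fix distinct points $x_1,\dots,x_L\in K$ and an index $i$, to be chosen later. By (P2), we can couple a copy $\Phi$ of $\Phi_{n_1}$ with a copy $\Phi'$ of $\Phi_{n_2}$ so that $\Phi x_i=\Phi'0$ with probability $1-o(1)$. Let $\Psi$ be an independent copy of $\Phi_{n_3}$, and put $x_0=\Phi x_1$. By Proposition~\ref{rbm}, with probability $1-o(1)$,
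\[
 r(\Phi K)\le e^{-n^{0.39}}\,,\qquad r(\Phi'B)\le e^{-n^{0.44}}\,,\qquad|\Psi\Phi x_j-\Psi\Phi x_k|\ge e^{-n^{0.41}}\quad(j\ne k)\,.
\]
By Proposition~\ref{deriv}, the law of large numbers and \eqref{mart}, with probability $1-o(1)$ we also have
\[
 \|D\Psi\|_\infty+\|D^2\Psi\|_\infty\le e^{n^{0.31}}\,,\qquad\|D\Psi(x_0)\|\ge e^{-n^{0.31}}\,,\qquad\|\wedge^2D\Psi\|_\infty\le e^{-cn^{0.6}}\,.
\]
On these events, and for large $n$, Lemma~\ref{flat} applies with $\rho=2e^{-n^{0.39}}$. It gives
\begin{equation}\label{onedim}
 |\Psi x-\Psi x'|\le2|u(x)-u(x')|+e^{-n^{0.59}}\quad\text{for all }x,x'\in\Phi K\cup\Phi'B\,.
\end{equation}

\emph{Step 2: the image of $B$ lies in the middle of the image of $K$.} By \eqref{onedim}, the numbers $u(\Phi x_j)$ are pairwise at least $\frac13e^{-n^{0.41}}$ apart. They are functions of $(\Phi,\Psi)$, whose law does not depend on $i$. At most two of them are strict extremes. So we can choose $i$, deterministically, such that $u(\Phi x_i)$ is a strict extreme with probability at most $2/L$.

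Suppose that it is not. On $\Phi'B$, which contains $\Phi x_i$, the function $u$ varies by at most $e^{n^{0.31}-n^{0.44}}$. Since $K$ is connected, it follows that $u(\Phi'B)\subset u(\Phi K)$. By \eqref{onedim}, $\Psi\Phi'B$ then lies in the $e^{-n^{0.59}}$-neighbourhood of $\Psi\Phi K$. This happens with probability at least $1-2/L-o(1)$.

\emph{Step 3: conclusion.} Apply the same $n$ further independent maps to both sets. If Step 2 succeeded, then by Proposition~\ref{deriv}(c) the first set stays in the $e^{-n^{0.58}}$-neighbourhood of the second, except with probability $O(n^{-2})$. If it failed, the conditional expectation of the sum of $g$ along the first set is at most $C\sqrt n$, by \eqref{loc}. Hence
\[
 \sum_{k<n}P^{n_2+n_3+k}g(B)\le\sum_{k<n}P^{n_1+n_3+k}g(K)+C\sqrt n\,\big(2/L+o(1)\big)\,.
\]
By \eqref{loc} again, removing the time shifts changes the sums by $O(\sqrt{n_2})=o(\sqrt n)$. Since $L$ is arbitrary, \eqref{goal} follows.
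\end{proof}

\subsection{The incipient attractor}
The operator $P$ also acts on functions of states in $B$. Consider a measure $\bM$ on $\{r>0\}$, either in the space of states or in the space of unordered pairs. We call $\bM$ \emph{admissible} if it is non-zero, $P$-invariant at $a=0$, and $\bM(r^\kappa)<\infty$ for all $\kappa>0$. We call it \emph{normalized} if in addition $\bM(\ell)=1$. Let $\mathcal I$ be the $\sigma$-algebra of sets $E$ with $P\one_E=\one_E$ almost everywhere.

\begin{lemma}\label{ratio}
Let $\bM$ be admissible.
\begin{enumerate}
\item[(a)] We have $\bM(\ell)>0$. For $g\in L^1(\bM)$, the sequence $\Sigma_ng/s_n$ converges almost everywhere to an $\mathcal I$-measurable function. If this limit is constant, it equals $\bM(g)/\bM(\ell)$.
\item[(b)] $\epsilon\,\bM(r^\epsilon)\to2\bM(\ell)/\hV$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operator $P$ is a positive contraction of $L^1(\bM)$. It is conservative, because $\Sigma_nr^\eta\ge c\Sigma_n\ell\to\infty$. The Chacon--Ornstein theorem \cite[Chapter 3]{kr} then states that $\Sigma_ng/\Sigma_nr^\eta$ converges almost everywhere to $g^*$, the conditional expectation of $g/r^\eta$ given $\mathcal I$ under the finite measure $r^\eta\bM$. By \eqref{loc}, $\ell^*\ge c>0$ and $\Sigma_ng/s_n\to g^*/\ell^*$. The claims follow from $\bM(g)=\bM(g^*r^\eta)$.

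(b) Integrate Lemma~\ref{ito} with $h(u)=e^{-\epsilon u}$. This gives
\[
 0=-\epsilon\,\bM(e^{-\epsilon U}\ell)+\tfrac12\epsilon^2(\hV+O(\epsilon))\,\bM(e^{-\epsilon U})+O(\epsilon^2)\,.
\]
Now use dominated convergence and the fact that $e^{-\epsilon U}/r^\epsilon\to1$ uniformly.
\end{proof}

\begin{proposition}\label{incip}
There is exactly one normalized measure $\hat\bN$ carried by proper states. For every test function $g$ and every proper state $(K,\nu)$ in $B$, we have $\Sigma_ng(K,\nu)/s_n\to\hat\bN(g)$. If $g_a\to g$ uniformly, with a common bound $|g_a|\le Cr^\kappa$, then $\hl^{-1}\hat\E\,g_a(A_a,\mu_a)\to\hat\bN(g)$ as $a\to0$ with $\hl>0$.
\end{proposition}
\begin{proof}
\emph{Step 1: limit points.} Consider the measures $g\mapsto\Sigma_ng(K,\nu)/s_n$ and $g\mapsto\hl^{-1}\hat\E\,g(A_a,\mu_a)$. By \eqref{loc} and Proposition~\ref{size}(b), their integrals of $r^\kappa$ are bounded for each $\kappa>0$. The space of states in $B$ is compact, so every sequence has a subsequence that converges vaguely on $\{r>0\}$. The region $\{r<\delta\}$ contributes $O(\delta^{\kappa/2})$ to the integral of $r^\kappa$. Hence the convergence extends to test functions, and also to families $g_a$ as in the statement. Applying this to $Pg$ and to $\ell$, we see that every limit point is normalized. The same argument works for pairs.

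\emph{Step 2: pairs.} For an admissible measure on pairs, $\mathcal I$ is trivial. Otherwise a non-trivial invariant set and its complement would, after removal of a null set, be disjoint non-empty absorbing sets, contrary to (P4). Apply this to the sum of two normalized measures. By Lemma~\ref{ratio}(a), the two measures coincide. By Step 1, for each test function $g$ on pairs, $\Sigma_ng/s_n$ therefore converges boundedly to the same constant at every pair of distinct points.

Let $\nu,\nu'$ have no atoms, and let $\phi$ be a Lipschitz function on $B$. Then
\[
 \big(\Phi_k\nu(\phi)-\Phi_k\nu'(\phi)\big)^2=-\frac12\iint\big(\phi(\Phi_kx)-\phi(\Phi_kx')\big)^2\,\rmd(\nu-\nu')^{\otimes2}(x,x')\,.
\]
The signed measure has total mass zero and does not charge the diagonal. Consequently
\begin{equation}\label{measures}
 \sum_{k<n}\E\big(\Phi_k\nu(\phi)-\Phi_k\nu'(\phi)\big)^2=o(\sqrt n)\,.
\end{equation}

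\emph{Step 3: uniqueness on proper states.} Drive two proper states by the same noise. By Proposition~\ref{merge} and \eqref{measures}, the expected number of times $k<n$ at which they are more than $\epsilon$ apart is $o(\sqrt n)$. For states at most $\epsilon$ apart, with diameters $r$ and $r'$, the values of a test function differ by at most $c(\epsilon)(r^{\kappa/2}+r'^{\kappa/2})$, where $c(\epsilon)\to0$ as $\epsilon\to0$. With \eqref{loc}, this gives
\[
 \Sigma_ng(K,\nu)-\Sigma_ng(K',\nu')=o(s_n)\,.
\]
So if $\Sigma_ng/s_n$ converges at one proper state, it converges at all of them to the same limit. By Lemma~\ref{ratio}(a), at most one normalized measure is carried by proper states.

\emph{Step 4: limit points are proper.} Let $\bM$ be a limit point from Step 1. Connectedness is a closed condition, so it remains to exclude atoms. Define a measure on pairs of distinct points by
\[
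 \bM_2(g)=\int\!\!\iint_{x\ne x'}g(\{x,x'\})\,\rmd\nu(x)\,\rmd\nu(x')\,\rmd\bM(K,\nu)\,.
\]
It is invariant, and it is normalized. Indeed, $\iint\ell(\{x,x'\})\,\rmd\nu\,\rmd\nu$ is a test function. The approximating measures are carried by proper states, so its integral against them tends to $1$, by \eqref{loc} or Proposition~\ref{size}(b) applied to pairs.

Let $\alpha(\nu)$ be the $\nu\otimes\nu$-measure of the diagonal. Then $\bM_2(r^\epsilon)\le\bM((1-\alpha)r^\epsilon)$. By Lemma~\ref{ratio}(b), both $\epsilon\bM_2(r^\epsilon)$ and $\epsilon\bM(r^\epsilon)$ tend to $2/\hV$. Hence $\epsilon\bM(\alpha r^\epsilon)\to0$. But injective maps preserve $\alpha$, so $\alpha\bM$ is either zero or admissible. Lemma~\ref{ratio} excludes the second case.
\end{proof}

\subsection{Entropy and dimension}
As usual, $h_{\rm top}(A)=\lim_{\delta\to0}\limsup_{t\to\infty}t^{-1}\log\operatorname{sep}(\omega,t,\delta)$. Here $\operatorname{sep}$ is the largest number of points of $A(\omega)$ any two of which are $\delta$-apart at some time in $[0,t]$. Entropy and dimension are shift invariant. So they are almost surely constant, and we may compute them under $\hat\PP$.

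We need the following way to \emph{split} a continuum. Let $r(K)>r_0$, $k\ge2$ and $\delta=r_0/(3k)$. Choose $x_0,\dots,x_{k-1}\in K$ with $|x_i-x_0|=3i\delta$. The component of $x_i$ in $K\cap B(x_i,\delta)$ reaches the boundary of this ball. We obtain $k$ subcontinua with diameters in $[\delta,2\delta]$ and mutual distances at least $\delta$. These conditions are closed, so such subcontinua can be selected measurably.

\begin{proposition}\label{entdim}
Part (iii) of Theorem~\ref{main} holds. For $\hat\bN$-almost every state, $K$ has Hausdorff and box dimension one and infinite length.
\end{proposition}
\begin{proof}
\emph{Upper bounds.} By Proposition~\ref{deriv}(a) and Kingman's theorem, $\lim n^{-1}\log\|D\Phi_n\|_\infty\le C\hl$. Since $\operatorname{sep}(\omega,t,\delta)\le(C\sup_{s\le t}\|D\varphi_s\|_\infty/\delta)^d$ for $\delta\le1$, we get $h_{\rm top}\le C\lambda$.

For the dimension we use the covering argument of Douady \& Oesterl\'e \cite{do}. Let $\hl\ge0$, and let $m$ be a large multiple of $m_0$. Let $G_1,G_2,\dots$ be the compositions of consecutive blocks of $m$ maps. Put $\alpha_j=\|DG_j\|_\infty$ and $\beta_j=\|\wedge^2DG_j\|_\infty^{1/2}\le\alpha_j$, so that $\beta_j$ bounds the second singular value of $DG_j$. By Proposition~\ref{deriv},
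\[
 \bar\alpha:=\E\log\alpha_1\le C(\sqrt m+\hl m)\,,\qquad\bar\beta:=-\E\log(5\beta_1)\ge cm\,.
\]
Suppose that a set has diameter at most $\rho$ and that $\rho\|D^2G_j\|_\infty\le\beta_j$. Its image under $G_j$ lies within $2\beta_j\rho$ of a segment of length $2\alpha_j\rho$. So the image is a union of at most $3\alpha_j/\beta_j$ sets of diameter at most $5\beta_j\rho$.

Start from a cover of $B$ by $Ce^{dk}$ sets of diameter $e^{-k}$, and iterate $k$ times. The variables $\log\alpha_j$, $\log\beta_j$ and $\log^+\|D^2G_j\|_\infty$ have exponential moments. By Cram\'er's bound, outside an event $E_k$ of probability $O(e^{-c_mk})$, the condition on $\rho$ holds at every step and
\begin{equation}\label{cover}
 \Phi_{mk}B\text{ is covered by }e^{(\bar\alpha+\bar\beta+C)k}\text{ sets of diameter at most }e^{-(\bar\beta-1)k}\,.
\end{equation}
Here $C$ does not depend on $m$. The attractor has the law of a subset of $\Phi_{mk}B$. The Borel--Cantelli lemma therefore gives $\overline{\dim}_BA\le(\bar\alpha+\bar\beta+C)/(\bar\beta-1)$. Letting $m\to\infty$ yields $\overline{\dim}_BA\le1+C\hl$.

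\emph{The incipient attractor.} Let $a=0$. By Lemma~\ref{ratio}(b), $\hat\bN(r>\delta)\le C(1+\log^+\frac1\delta)$. By invariance, the states with $r>\epsilon$ that have no cover as in \eqref{cover} have $\hat\bN$-measure at most
\[
 \E\big[\one_{E_k}\,\hat\bN\big(r>\epsilon/(M_1\cdots M_{mk})\big)\big]=O(ke^{-c_mk/2})\,.
\]
As before, $\overline{\dim}_BK\le1$ almost everywhere. A non-degenerate continuum has Hausdorff dimension at least one.

Let $E$ be the set of states with $r(K)\ge\epsilon$ and length $\mathcal H^1(K)\le L$. Given a proper state, split $K$ into more than $2L/\epsilon$ disjoint subcontinua. By Proposition~\ref{merge}, their images are all $\epsilon/4$-close to $\Phi_kB$, except at an expected number $o(\sqrt n)$ of times $k<n$. At the other times, $r(\Phi_kK)\ge\epsilon$ forces each image to have diameter at least $\epsilon/2$, so $\Phi_kK$ has length greater than $L$. Hence $\Sigma_n\one_E=o(s_n)$, and $\hat\bN(E)=0$ by Lemma~\ref{ratio}(a).

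\emph{Lower bounds.} Let $\hl>0$. Apply Lemma~\ref{ito} to $h(u)=u-e^{-\kappa u}$ with $\kappa$ small. We obtain $H=-\log r+O(1)$ and $r_0>0$ such that $PH-H\le-\hl$ on $\{r\le r_0\}$.

Fix $k\ge2$ and $\delta=r_0/(3k)$. We follow a random line of continua $Z_n\subset\Phi_nA$, starting from $Z_0=A$. If $r(Z_n)>r_0$, split $Z_n$ and replace it by one of the $k$ pieces, chosen uniformly and independently. Then apply $F_{n+1}$ to obtain $Z_{n+1}$. A splitting raises $H$ by at most $\log k+C$, and leaves it at most $\log k+C$. An application of a map changes $H$ by at most $-\hl$ plus a martingale difference of bounded variance. The martingale is $o(n)$ almost surely, and $H$ is bounded below. So the number $J_n$ of splittings before time $n$ satisfies
\[
 \liminf_{n\to\infty}\frac{J_n\log k}{n}\ge\lambda':=\frac{\hl\log k}{\log k+C}\,.
\]
Counting from the last splitting, we also get $H(Z_n)=o(n)$.

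Fix $\epsilon>0$. For almost every $\omega$ and all large $n$, with conditional probability at least $\frac12$ we have $J_n\log k\ge(\lambda'-\epsilon)n$ and $r(Z_n)\ge e^{-\epsilon n}$. Each sequence of choices has conditional probability $k^{-J_n}$. So there are at least $\frac12e^{(\lambda'-\epsilon)n}$ sequences with these two properties. Two different lines are $\delta$-apart at the time when they part. Hence $\bar\tau h_{\rm top}\ge\lambda'$, and $k\to\infty$ gives $h_{\rm top}\ge\lambda$.

Let $C_1=1+\E\log M$. By \eqref{bilip}, for large $n$ the final continua of these lines are more than $e^{-C_1n}$ apart. Each of them needs at least $e^{(C_1-\epsilon)n}$ sets of diameter $e^{-C_1n}$ to be covered. So $\Phi_nA$ needs at least $\frac12e^{(C_1+\lambda'-2\epsilon)n}$ such sets. By stationarity the same holds for $A$ with probability tending to one, and hence almost surely for infinitely many $n$. Therefore $\overline{\dim}_BA\ge1+\hl/C_1$.
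\end{proof}

\subsection{Return to continuous time}
\begin{proof}[Proof of Theorem~\ref{main}]
The assertions before (i) were proved after \eqref{mart} and in Proposition~\ref{dich}, and (iii) is Proposition~\ref{entdim}.

(i) Define $\bN(g)=\hat\bN(\tilde g)$, with $\tilde g$ as in \eqref{kac} at $a=0$. This measure is stationary for $\varphi^0$. Indeed, shifting the integral over $[0,\tau]$ by $s\le1$ removes $[0,s]$ and adds $[\tau,\tau+s]$, and these contribute equally because $\hat\bN$ is invariant. By \eqref{bilip}, the properness, dimension and infinite length of almost every state pass from $\hat\bN$ to $\bN$.

For a test function $g$, the function $\tilde g$ is continuous in $(a,K,\nu)$, and $|\tilde g|\le C\E[\tau M]\,r^\kappa$. Since $\hl=\bar\tau\lambda$, the first equality in \eqref{twolimits} follows from \eqref{kac} and Proposition~\ref{incip}.

For the second we may assume $g\ge0$. The interval $[0,\tau]$ contributes a finite expectation, and the state at time $\tau$ is proper and lies in $B$. By Proposition~\ref{incip}, \eqref{loc} and bounded convergence,
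\[
 \frac1{s_n}\,\E\int_0^{\tau_n}g(\varphi^0_sK,\varphi^0_s\nu)\,\rmd s\to\bN(g)\,.
\]
Let $n_\pm=\lfloor(1\pm\epsilon)t/\bar\tau\rfloor$. Then $\tau_{n_-}\le t\le\tau_{n_+}$ outside an event of exponentially small probability. This event is negligible by Cauchy--Schwarz and Lemma~\ref{down}. Since $s_{n_\pm}\sim\sqrt{2(1\pm\epsilon)Vt/\pi}$, the second equality follows.

For $g=\min\{r,1\}^\epsilon$, \eqref{bilip} shows that $\tilde g/r^\epsilon\to\bar\tau$ uniformly as $\epsilon\to0$. By Lemma~\ref{ratio}(b), $\epsilon\bN(g)\to2\bar\tau/\hV=2/V$. Karamata's Tauberian theorem gives $\bN(r>\delta)\sim\frac2V\log\frac1\delta$.

(ii) Under $\hat\PP$, the variables $\lambda U(A)$ are tight by Proposition~\ref{size}(b). Apply Proposition~\ref{rbm} with $\epsilon=\lambda$ and $\beta=\bar\tau$. Every limit law is then stationary for the reflected Brownian motion, so it is exponential with mean $\hV(0)/(2\bar\tau)=V/2$. By \eqref{kac} and \eqref{bilip}, $-\lambda\log r(A)$ has the same limit under $\PP$.

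By Lemma~\ref{down}, the change of $\log r(A)$ on $[0,\tau_1]$ is bounded by a random variable that does not depend on $a$. So Proposition~\ref{rbm} applies under $\PP$ from time $\tau_1$ on. Between $\tau_{j-1}$ and $\tau_j$ the change is at most $\log M_j$, and $\lambda\max_{j\le t/\lambda^2}\log M_j\to0$ in probability. Finally, the time change $\tau_j\sim\bar\tau j$ turns drift $-\bar\tau$ and variance $\hV(0)$ into drift $-1$ and variance $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first claim is \eqref{twolimits} with $g=r$. Put $u(t)=\E\diam\varphi^0_t(\R^d)$. The closure of $\varphi^0_\tau(\R^d)$ is a continuum in $B$ and carries a measure without atoms. So the proof above gives $\int_1^tu(s)\,\rmd s\sim c_*\sqrt{2Vt/\pi}$. The function $u$ is non-increasing, because the pullback images of $\R^d$ decrease. The monotone density theorem gives the second claim.
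\end{proof}

\begin{remark}
The bifurcation takes place in the Hopf normal form \eqref{hopf} for all $\alpha,\beta\in\R$ and $\sigma>0$. By rotational symmetry, a common invariant line would make all Jacobians scalar, so the drift is always irreducible. The proofs of (P2) and \eqref{mean} use only \eqref{diss} and irreducibility, so $\lambda_1$ is continuous in $b$. It is negative at $b=0$ by \cite[Theorem C]{delr}, and it tends to infinity as $b\to\infty$ by \cite{b25}. Hence Theorem~\ref{main} applies at the critical shear $b_0=\inf\{b>0:\lambda_1>0\}$, and this value is a limit of chaotic parameters.
\end{remark}

\section{Summary and outlook}\label{sec4}
For irreducible dissipative equations with additive noise, a change of sign of the top Lyapunov exponent always has the same effect on the attractor. A random equilibrium turns into a continuum whose dimension starts at one. Its size follows a law with the single parameter $V$, and its shape is drawn from a measure $\bN$ that is determined by the critical flow.

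Several questions remain. We have not shown that $h_{\rm top}/\lambda$ and $(\overline{\dim}_BA-1)/\lambda$ converge, nor that the lower bound in (iii) holds for the Hausdorff dimension. Degenerate and multiplicative noise are not covered. This includes the cylinder model of \cite{elr}, where the set attractor winds around the cylinder, so that (P1) fails and only a statement about sample measures can be expected. It would also be interesting to treat dissipative stochastic partial differential equations, where a replacement for (P2) is needed.

\end{document}
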